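\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\newcommand{\TV}{d_{\operatorname{TV}}}

\numberwithin{equation}{section}

\begin{document}

\title[Efficient conditional disclosure of secrets]{Efficient conditional disclosure of secrets for circuits of polylogarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every polynomial over $\F_2$ with polynomial-size circuits and polylogarithmic degree has an information-theoretic conditional disclosure scheme running in polynomial time. For polynomial degree, and for all languages in $\mathrm{LOGCFL}$, the time is $n^{O(\log n/\log\log n)}$. The bounds obtained from branching programs are $n^{O(\log\log n)}$ and $n^{O(\log n)}$ respectively.
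\end{abstract}
\maketitle

\section{Introduction}

Let $f : \{0,1\}^n \rightarrow \{0,1\}$ be a function. Suppose that $n$ parties, who know a secret and share some randomness, each hold one bit of a string $x$. They wish to send one message each to a referee, who knows $x$ and has unlimited computing power, in such a way that the referee learns the secret if $f(x) = 1$ and learns nothing if $f(x) = 0$. This is the problem of \emph{conditional disclosure of secrets}, introduced by Gertner, Ishai, Kushilevitz and Malkin \cite{gikm}. It is the information-theoretic form of privacy-free garbling \cite{fno}.

\begin{definition}[Disclosure scheme]
A disclosure scheme for $f$ consists of a randomised encoder and a deterministic decoder. Given a secret $m \in \{0,1\}$, the encoder produces a public string $P$ and two labels $\Lambda_i^0, \Lambda_i^1$ for each $i \in [n]$. The \emph{view} on input $x$ is the random variable
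\[ W(x,m) := (P, \Lambda_1^{x_1}, \dots, \Lambda_n^{x_n}). \]
The scheme has \emph{error} $\eps$ if the following hold for every $x$.
\begin{enumerate}
\item If $f(x) = 1$, then for each $m$ the decoder recovers $m$ from $x$ and $W(x,m)$ with probability at least $1 - \eps$.
\item If $f(x) = 0$, then $\TV(W(x,0), W(x,1)) \leq \eps$.
\end{enumerate}
The \emph{cost} of the scheme is the larger of the running times of the encoder and the decoder.
\end{definition}

If running time is ignored, very short messages suffice. Liu, Vaikuntanathan and Wee \cite{lvw} showed that length $2^{O(\sqrt{n}\log n)}$ is enough for every $f$. Ball, Podolskii and Prior \cite{bpp} have recently reduced this to $n^{O(\log n)}$, even when $x$ is to be hidden from the referee. These protocols work from the truth table of $f$ and take exponential time. It is a long-standing problem, raised again in \cite[Section 1.4]{bpp} for the input-hiding version, to find efficient schemes for functions with small circuits.

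Schemes of polynomial cost are known for formulas, branching programs and span programs \cite{fkn,gikm,ik,iw}, and for some special number-theoretic predicates \cite{bi}. To describe what this gives for circuits, we need the appropriate notion of depth.

\begin{definition}
A \emph{circuit} is an arithmetic circuit over $\F_2$, with addition gates of arbitrary fan-in and multiplication gates of fan-in two. Its \emph{size} is the number of gates, including inputs and constants. The \emph{multiplicative depth} of a gate is the largest number of multiplication gates on a path ending at that gate, and the multiplicative depth of the circuit is that of its output.
\end{definition}

A circuit of size $s$ and multiplicative depth $h \geq 1$ unfolds into a formula of size $s^{O(h)}$, and so the function it computes has a disclosure scheme of cost $s^{O(h)}$. We know of no earlier scheme with an exponent $o(h)$. In particular, polynomial cost was available for general circuits only when $h$ is bounded. Our main theorem divides the exponent by $\log\log s$.

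\begin{theorem}\label{mainthm}
Let $f$ be computed by a circuit of size $s \geq 16$ and multiplicative depth $h$, and let $\kappa$ be a positive integer. Then $f$ has a disclosure scheme with error $2^{-\kappa}$ and cost
\[ (s\kappa)^{O(1 + h/\log\log s)}. \]
The implied constant is absolute, and the encoder and decoder are fixed algorithms which take the circuit and $\kappa$ as input.
\end{theorem}

Combining this with standard depth reductions gives the statements in the abstract. Here the degree of a polynomial is its degree as an element of $\F_2[X_1,\dots,X_n]$, and the algorithms are allowed a circuit depending on $n$ as advice.

\begin{corollary}\label{cor}
Let $f_n : \{0,1\}^n \rightarrow \{0,1\}$ be a sequence of functions.
\begin{enumerate}
\item If $f_n$ is given by a polynomial over $\F_2$ of degree $(\log n)^{O(1)}$ with a circuit of size $n^{O(1)}$, then it has a disclosure scheme with error $2^{-n}$ and cost $n^{O(1)}$.
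\item If $f_n$ is given by a polynomial over $\F_2$ of degree $n^{O(1)}$ with a circuit of size $n^{O(1)}$, or if the $f_n$ decide a language in $\mathrm{LOGCFL}$, then $f_n$ has a disclosure scheme with error $2^{-n}$ and cost $n^{O(\log n/\log\log n)}$.
\end{enumerate}
\end{corollary}

The functions in part (1) are not known to have branching programs or span programs of polynomial size. A typical example is the number, modulo $2$, of homomorphisms from a complete binary tree with $\log n$ leaves to an input graph on $n$ vertices. Dynamic programming gives a circuit of polynomial size, whilst the natural branching program has size $n^{\Theta(\log\log n)}$.

We fall short of solving the general problem. Theorem \ref{mainthm} gives polynomial cost for multiplicative depth $O(\log\log s)$, but not for all circuits, nor for all circuits of polynomial degree. Moreover our schemes have a nonzero, exponentially small error, and they do not hide $x$. In Appendix \ref{app} we prove that the step responsible for the factor $\log\log s$ is essentially optimal.

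The closest earlier work is the \emph{signed-cycle} protocol for conditional disclosure with quantum messages, an AI-generated construction presented by May \cite{may}. We take two ideas from it. The first is to let the referee see a line through the input, whilst the encoder evaluates the polynomial at one hidden point of that line. The second is to hide an occasional test signal in a background which dominates it, as in the convex split lemma of Anshu, Devabathini and Jain \cite{adj}. In \cite{may} both the signal and the background are quantum states, and no classical scheme is obtained. What is new here is a classical substitute for these states, whose cost is exponential in the degree but which uses the polynomial only as a black box, together with its application to circuits.

\emph{Notation.} We write $[N] = \{1,\dots,N\}$, and $\log$ denotes the logarithm to base $2$. The total variation distance between two distributions, or between the laws of two random variables, is $\TV$. A string $\sigma \in \F_2^L$ is \emph{even} or \emph{odd} according to the sum of its coordinates $\sigma(1),\dots,\sigma(L)$. Our algorithms may sample uniformly from $[L]$. Simulating this with fair coins adds an arbitrarily small error and does not affect any of the results.

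\section{Plan of the proof}

Let $F$ be a polynomial of degree $D$ over $\F_2$. The value $F(x)$ is the sum of the values of $F$ at the other points of any line through $x$, provided that we work in an extension field with at least $D+2$ elements. This is the self-reduction of Beaver and Feigenbaum \cite{bf}, which underlies the local decoding of Reed--Muller codes. Keeping one bit of each value, we find that $F(x)$ is the parity of a string $\sigma$ of length $L = O(D)$.

The encoder does not know $x$. It can, however, pick a random point $z$ and arrange for the labels to reveal a parametrised line through $x$ and $z$, without revealing where on the line $z$ lies. The referee then knows the whole of $\sigma$. The encoder knows a single coordinate of $\sigma$, and the referee does not know which.

In Section \ref{sec3} we show that this is enough to disclose a secret precisely when $\sigma$ is even. The encoder publishes a random even string which is \emph{wrong} in the one coordinate that it knows. If $\sigma$ is even then there is one even string, namely $\sigma$ itself, which can never be published in this way, and its appearance can serve as a signal. If $\sigma$ is odd then every even string is published with comparable probability, and a weak signal is lost in the noise. The signal is rare, so $2^{O(L)}$ independent lines are needed.

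In Section \ref{sec4} we deduce that $F$ has a scheme with messages of length $2^{O(D)}$, in which both algorithms merely evaluate $F$. This has polynomial cost when $D \leq \log s$, that is to say for about $\log\log s$ layers of multiplications. Finally, in Section \ref{sec5}, we cut a circuit into slices of that depth and use the labels of each slice as the secrets of the slice below. This is the usual way to compose information-theoretic garblings (see \cite{ik}); slices of doubly logarithmic depth have been used for a different purpose in \cite{bgi,couteau}.

\section{Parity from one hidden coordinate}\label{sec3}

\begin{proposition}\label{parity}
Let $L \geq 2$ and $\kappa \geq 1$ be integers. There is an integer $N \leq 2\kappa^3 L 4^L$ and a randomised algorithm which, given a bit $m$ and pairs $(\lambda_i, c_i) \in [L] \times \F_2$ for $i \in [N]$, outputs a string of $LN$ bits, with the following properties. Fix $\sigma_1,\dots,\sigma_N \in \F_2^L$, and let $R_m$ be the law of the output when the $\lambda_i$ are independent and uniform and $c_i = \sigma_i(\lambda_i)$.
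\begin{enumerate}
\item If all the $\sigma_i$ are even, then a decoder which knows the $\sigma_i$ recovers $m$ from a sample of $R_m$ with probability at least $1 - 2^{-\kappa}$.
\item If all the $\sigma_i$ are odd, then $\TV(R_0,R_1) \leq 2^{-\kappa}$.
\end{enumerate}
The algorithm and the decoder run in time polynomial in $\kappa 2^L$.
\end{proposition}

\begin{proof}
Let $\eta$ be the reciprocal of the power of two lying in $[\kappa L 2^L, 2\kappa L 2^L)$, and set $M := \kappa 2^L/\eta$ and $N := \kappa M$. Then $N \leq 2\kappa^3 L4^L$, and
\begin{equation}\label{params} M\eta 2^{1-L} = 2\kappa, \qquad M\eta^2 L \leq 1. \end{equation}

Write $E \subset \F_2^L$ for the set of even strings and $U$ for the uniform distribution on $E$. Given a bit $b$ and a pair $(\lambda,c)$, we sample $g \in E$ as follows. If $b = 0$, then $g$ is uniform among the $2^{L-2}$ even strings with $g(\lambda) \neq c$. If $b = 1$, then with probability $1-\eta$ we do the same, and with probability $\eta$ we draw $g$ from $U$.

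Let $Q_{b,\sigma}$ be the law of $g$ when $\lambda$ is uniform and $c = \sigma(\lambda)$. Writing $d$ for Hamming distance and averaging over $\lambda$, we have
\begin{equation}\label{density} Q_{0,\sigma}(g) = \frac{2d(g,\sigma)}{L}\, U(g), \qquad Q_{1,\sigma} = (1-\eta)Q_{0,\sigma} + \eta U. \end{equation}

The algorithm splits $[N]$ into blocks $I_1,\dots,I_\kappa$ of size $M$, and picks bits $b_1,\dots,b_\kappa$ uniformly subject to $b_1 + \cdots + b_\kappa = m$ in $\F_2$. For each $j$ and each $i \in I_j$, it independently samples $g_i$ from $b_j$ and $(\lambda_i,c_i)$ by the rule above. It outputs $(g_1,\dots,g_N)$. Conditionally on the $b_j$, the $g_i$ are independent, and those in the $j$th block have the joint law
\[ S_{j,b_j} := \bigotimes_{i \in I_j} Q_{b_j,\sigma_i}. \]

Suppose first that all the $\sigma_i$ are even. The decoder declares that $b_j = 1$ if and only if $g_i = \sigma_i$ for some $i \in I_j$, and outputs the sum of the declared bits. By \eqref{density},
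\[ Q_{0,\sigma_i}(\sigma_i) = 0 \quad \mbox{and} \quad Q_{1,\sigma_i}(\sigma_i) = \eta 2^{1-L}. \]
Thus the declaration is always right when $b_j = 0$, and by \eqref{params} it is wrong with probability at most $e^{-2\kappa}$ when $b_j = 1$. Since $\kappa e^{-2\kappa} \leq 2^{-\kappa}$, this proves (1).

Now suppose that all the $\sigma_i$ are odd. An odd string $\sigma$ has distance at least $1$ from every $g \in E$, so \eqref{density} gives $U \leq \frac{L}{2} Q_{0,\sigma}$ throughout $E$. Hence
\[ \sum_{g \in E} \frac{Q_{1,\sigma}(g)^2}{Q_{0,\sigma}(g)} = 1 + \eta^2\Big( \sum_{g \in E} \frac{U(g)^2}{Q_{0,\sigma}(g)} - 1\Big) \leq 1 + \frac{\eta^2 L}{2}. \]
The left-hand side is multiplicative under products of distributions. By \eqref{params}, it follows that $\sum_y S_{j,1}(y)^2/S_{j,0}(y) \leq e^{1/2}$, and so by the Cauchy--Schwarz inequality
\[ \TV(S_{j,0},S_{j,1}) \leq \tfrac{1}{2}(e^{1/2}-1)^{1/2} < \tfrac{1}{2}. \]
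We finish with the XOR lemma of Sahai and Vadhan \cite{sv}. Expanding the product shows that
\[ R_0 - R_1 = 2^{1-\kappa} \bigotimes_{j=1}^{\kappa} (S_{j,0} - S_{j,1}). \]
Taking $\ell^1$-norms, we obtain $\TV(R_0,R_1) = \prod_j \TV(S_{j,0},S_{j,1}) \leq 2^{-\kappa}$, which is (2).
\end{proof}

\section{The basic scheme}\label{sec4}

Fix an integer $D \geq 1$, and let $q$ be the least power of two with $q \geq D+2$. Put $K := \F_q$ and $L := q-1$, so that $3 \leq L \leq 2D+1$. We identify $[L]$ with $K^{\times}$, and we fix an $\F_2$-linear map $\pi : K \rightarrow \F_2$ with $\pi(1) = 1$.

Let $F \in \F_2[X_1,\dots,X_n]$ have degree at most $D$. For $x \in \F_2^n$ and $a \in K^n$, define a string $\sigma_{x,a} \in \F_2^L$ by
\[ \sigma_{x,a}(\lambda) := \pi(F(x + \lambda a)), \qquad \lambda \in K^{\times}. \]

\begin{lemma}\label{line}
The string $\sigma_{x,a}$ is even if and only if $F(x) = 0$.
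\end{lemma}

\begin{proof}
We have $\sum_{\lambda \in K} \lambda^j = 0$ for $0 \leq j \leq q-2$, with the convention that $0^0 = 1$. The polynomial $\lambda \mapsto F(x+\lambda a)$ has degree at most $q-2$, so its values on $K$ sum to zero. As $K$ has characteristic two, this says that $\sum_{\lambda \neq 0} F(x+\lambda a) = F(x)$. Now apply $\pi$, noting that $F(x) \in \F_2$.
\end{proof}

The next proposition is the key to the proof. Note that the length of a label, and that of the public string, depend neither on $n$ nor on the complexity of $F$.

\begin{proposition}\label{basic}
Let $\kappa$ be a positive integer and set $B := 18\kappa^3 64^D$. There is a disclosure scheme with error $2^{-\kappa}$ for the indicator function of $\{x \in \F_2^n : F(x) = 0\}$, in which the public string and the labels have fixed lengths, each at most $B$. The encoder and decoder each evaluate $F$ at no more than $B$ points of $K^n$, and otherwise run in time $(nB)^{O(1)}$.
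\end{proposition}

\begin{proof}
Let $N$ be as in Proposition \ref{parity}. For each $i \in [N]$ the encoder picks $z_i \in K^n$ and $\lambda_i \in K^{\times}$, uniformly and independently, and computes
\[ c_i := \pi(F(z_i)). \]
The public string $P$ is the output of the algorithm of Proposition \ref{parity} on the secret $m$ and the pairs $(\lambda_i,c_i)$. For $v \in [n]$ and $\xi \in \F_2$, the label is
\[ \Lambda_v^{\xi} := \big( \lambda_i^{-1}(z_i(v) + \xi) \big)_{i \in [N]} \in K^N. \]

Fix $x$. The labels $\Lambda_1^{x_1},\dots,\Lambda_n^{x_n}$ are simply a list of the coordinates of the vectors
\[ a_i := \lambda_i^{-1}(z_i + x), \qquad i \in [N]. \]
The map $(z_i,\lambda_i) \mapsto (a_i,\lambda_i)$ is a bijection from $K^n \times K^{\times}$ to itself. Consequently the law of $(a_1,\dots,a_N)$ does not depend on $m$, and conditionally on these vectors the $\lambda_i$ are still independent and uniform. Moreover $z_i = x + \lambda_i a_i$, and so
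\[ c_i = \sigma_{x,a_i}(\lambda_i). \]
Conditionally on $a_1,\dots,a_N$, then, the public string has the law $R_m$ of Proposition \ref{parity} for the strings $\sigma_i := \sigma_{x,a_i}$. The decoder can compute these strings with $LN$ evaluations of $F$.

If $F(x) = 0$ then all the $\sigma_i$ are even by Lemma \ref{line}, and Proposition \ref{parity} (1) shows that the decoder recovers $m$ with probability at least $1 - 2^{-\kappa}$. If $F(x) = 1$ then they are all odd. In that case we apply Proposition \ref{parity} (2) and average over the $a_i$ to get $\TV(W(x,0),W(x,1)) \leq 2^{-\kappa}$.

Finally, each label has $N\log q \leq LN$ bits, the public string has $LN$ bits, and
\[ LN \leq 2\kappa^3(2D+1)^2 4^{2D+1} \leq B, \]
because $(2D+1)^2 \leq \frac{9}{4} \cdot 4^D$.
\end{proof}

\section{From low degree to circuits}\label{sec5}

It remains to prove Theorem \ref{mainthm} and its corollary. Fix a circuit as in the theorem, and set
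\[ t := \lfloor \log\log s\rfloor, \qquad D := 2^t, \qquad r := \max(1,\lceil h/t\rceil). \]
Thus $2^D \leq s$, $r \leq s$ and $r = O(1 + h/\log\log s)$.

Let $V_0$ be the set of input gates. For $1 \leq j < r$ let $V_j$ be the set of gates of multiplicative depth at most $jt$, and let $V_r$ consist of the output gate alone. If we regard the gates in $V_{j-1}$ as independent variables, then each $w \in V_j$ computes a polynomial $F_{j,w}$ in these variables.

\begin{lemma}\label{slice}
Each $F_{j,w}$ has degree at most $D$, and can be evaluated at a point with coordinates in $K$ in time $s^{O(1)}$.
\end{lemma}

\begin{proof}
We claim that a gate of multiplicative depth $\delta$ computes a polynomial of degree at most $2^{\max(\delta - (j-1)t,\,0)}$ in the gates of $V_{j-1}$. This is clear for the gates of $V_{j-1}$ and for constants, and it is preserved by addition gates. A multiplication gate outside $V_{j-1}$ has $\delta > (j-1)t$, and its two inputs have multiplicative depth at most $\delta-1$, so the claim follows by induction. For $w \in V_j$ we have $\delta \leq jt$, which gives the bound on the degree. The polynomial is evaluated by running the relevant part of the circuit over $K$.
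\end{proof}

We will use Proposition \ref{basic} with $\kappa' := 100s^2\kappa$ in place of $\kappa$, and we call each use of it a \emph{run}. The corresponding value of $B$ is at most $18\kappa'^3s^6$.

For $j = r, r-1,\dots,0$ in turn, the encoder constructs two labels $\Lambda_{j,w}^0$ and $\Lambda_{j,w}^1$ for every $w \in V_j$, all of some length $k_j$. At level $r$ the two labels of the output gate are
\[ \Lambda^0_{r,w} := 0, \qquad \Lambda^1_{r,w} := m, \]
so that $k_r = 1$. Suppose that the labels at level $j \geq 1$ have been constructed. For every $w \in V_j$, every $c \in \F_2$ and every $i \in [k_j]$, perform a run with fresh randomness, in which the polynomial is $F_{j,w} + c$ and the secret is the $i$th bit of $\Lambda_{j,w}^c$. Let $P_j$ be the concatenation of the public strings of these runs. For $v \in V_{j-1}$ and $\xi \in \F_2$, let $\Lambda_{j-1,v}^{\xi}$ be the concatenation of the labels which these runs assign to the variable $v$ and the value $\xi$. The encoder outputs $P := (P_1,\dots,P_r)$ and the labels at level $0$.

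We have $k_{j-1} \leq 2sBk_j$, so the total number $Z$ of runs satisfies
\[ Z \leq \sum_{j=1}^r 2s(2sB)^{r-j} \leq (2sB)^r \leq (36\kappa'^3s^7)^r. \]
In particular $Z = (s\kappa)^{O(r)}$, and by Lemma \ref{slice} the running time of the encoder is of the same form. Furthermore
\[ \log Z \leq s(26 + 13\log s + 3\log\kappa) \leq 42s^2\kappa, \]
and therefore
\begin{equation}\label{total-error} Z2^{-\kappa'} \leq 2^{-\kappa}. \end{equation}

Now fix an input $x$, and write $w(x)$ for the value of the gate $w$ on this input. We say that the label $\Lambda_{j,w}^c$, and the runs whose secrets are its bits, are \emph{active} if $c = w(x)$, and \emph{inactive} otherwise. Exactly half of the runs are active. At the point $(v(x))_{v \in V_{j-1}}$, the polynomial $F_{j,w}+c$ takes the value $0$ if $c = w(x)$ and the value $1$ otherwise. Write $W_j$ for the random variable consisting of $P_{j+1},\dots,P_r$ and the active labels at level $j$. Thus $W_0 = W(x,m)$, and $W_{j-1}$ is made up of $P_{j+1},\dots,P_r$ together with the views, at that point, of all the runs at level $j$.

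Suppose that $f(x) = 1$. The decoder computes all the values $w(x)$. Given $W_{j-1}$, it decodes the active runs at level $j$, and thereby obtains $W_j$. It ends with $W_r$, which is $m$. By the union bound and \eqref{total-error}, all of these decodings are correct with probability at least $1 - 2^{-\kappa}$. The time taken is $(s\kappa)^{O(r)}$.

Suppose instead that $f(x) = 0$, so that $W_r = 0$ whatever the value of $m$. For $1 \leq j \leq r$, let $\Phi_j$ be the following randomised map, which depends on $x$ but not on $m$. Given a value of $W_j$, set all the inactive labels at level $j$ to zero, perform the runs at level $j$, and output the resulting value of $W_{j-1}$. We claim that
\begin{equation}\label{hybrid} \TV(W_{j-1}, \Phi_j(W_j)) \leq Z_j 2^{-\kappa'}, \end{equation}
where $Z_j$ is the number of inactive runs at level $j$. To see this, condition on $P_{j+1},\dots,P_r$ and on \emph{all} the labels at level $j$. In both experiments the views of the runs at level $j$ are then independent. An active run has the same secret in both. An inactive run may have different secrets, but its polynomial takes the value $1$, so by Proposition \ref{basic} its two views are within $2^{-\kappa'}$ of one another. Summing over the inactive runs and removing the conditioning gives \eqref{hybrid}.

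Applying a randomised map cannot increase total variation distance. It follows from \eqref{hybrid} that, for each $m$, the view $W(x,m)$ lies within $\frac{1}{2}Z2^{-\kappa'}$ of
\[ \Phi_1(\Phi_2(\cdots \Phi_r(0)\cdots)), \]
whose law does not depend on $m$. By \eqref{total-error} we have $\TV(W(x,0),W(x,1)) \leq 2^{-\kappa}$. Theorem \ref{mainthm} is proved.

\begin{proof}[Proof of Corollary \ref{cor}]
We use two published results. The first is the depth reduction of Valiant, Skyum, Berkowitz and Rackoff \cite{vsbr} (see also \cite{ajmv}): a polynomial of degree $\Delta \geq 2$ with a circuit of size $s$ has a circuit of size $(s\Delta)^{O(1)}$ and multiplicative depth $O(\log\Delta)$. The second is that every language in $\mathrm{LOGCFL}$ is decided by a family of circuits over $\F_2$ of size $n^{O(1)}$ and multiplicative depth $O(\log n)$. This is the inclusion $\mathrm{LOGCFL} \subseteq \mathrm{SAC}^1$ of Venkateswaran \cite{ven}, combined with the non-uniform inclusion $\mathrm{SAC}^1 \subseteq \oplus\mathrm{SAC}^1$ of G\'al and Wigderson \cite{gw}.

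In each case we therefore have a circuit of size $s$ with $n \leq s \leq n^{O(1)}$. Its multiplicative depth is $O(\log\log n)$ in part (1) and $O(\log n)$ in part (2). Apply Theorem \ref{mainthm} with $\kappa = n$.
\end{proof}

\appendix

\section{The exponential loss}\label{app}

If the number $N$ in Proposition \ref{parity} could be taken polynomial in $L$, with polynomial running time, then Section \ref{sec4} would give schemes of polynomial cost for all circuits of polynomial degree. With quantum messages such a saving is possible \cite{may}. We show here that with classical messages it is not, however long the message and however slow the encoder. This is a limitation of the method of Section \ref{sec3}; it is not a lower bound for disclosure schemes in general.

\begin{proposition}\label{lower}
Let $L \geq 2$. Suppose that a randomised map from bits $m$ and pairs $(\lambda_i,c_i)_{i \in [N]}$ to some finite set has properties \textup{(1)} and \textup{(2)} of Proposition \ref{parity}, with $2^{-\kappa}$ replaced by $\frac{1}{100}$. Then $N \geq 2^{L-5}$.
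\end{proposition}

The reason is that entropy hardly notices the parity of $\sigma$. In what follows, $H$ is Shannon entropy, defined with natural logarithms.

\begin{lemma}\label{entropy}
Let $L \geq 2$, and let $\mu_{\lambda,c}$, for $\lambda \in [L]$ and $c \in \F_2$, be probability distributions on a finite set $Y$. For $\sigma \in \F_2^L$ put $p_\sigma := \frac{1}{L}\sum_\lambda \mu_{\lambda,\sigma(\lambda)}$. Then the averages of $H(p_\sigma)$ over even $\sigma$ and over odd $\sigma$ differ by at most $2^{3-L}$.
\end{lemma}

\begin{proof}
Let $\chi(\sigma)$ be $1$ if $\sigma$ is even and $-1$ if $\sigma$ is odd. The difference in question is $2\E_\sigma\chi(\sigma)H(p_\sigma)$, where $\sigma$ is uniform in $\F_2^L$. For $u \geq 0$ we have
\[ -u\ln u = \int_0^\infty \big(1 - e^{-\theta u} - u(1-e^{-\theta})\big)\frac{d\theta}{\theta^2}. \]
Indeed, both sides vanish at $0$ and $1$ and have second derivative $-1/u$.

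Fix $y \in Y$ and take $u = p_\sigma(y)$. This is a sum of functions of single coordinates of $\sigma$, so it is orthogonal to $\chi$, as are the constants. The only term to survive averaging against $\chi$ is
\[ \E_\sigma \chi(\sigma)e^{-\theta p_\sigma(y)} = \prod_{\lambda=1}^L \frac{e^{-\theta\mu_{\lambda,0}(y)/L} - e^{-\theta\mu_{\lambda,1}(y)/L}}{2}. \]
Put $\beta(y) := \frac{1}{L}\sum_{\lambda,c}\mu_{\lambda,c}(y)$. Each numerator is at most $\min(1,\theta\beta(y))$ in absolute value, and there are at least two of them. Hence
\[ \big|\E_\sigma\chi(\sigma)\, p_\sigma(y)\ln p_\sigma(y)\big| \leq 2^{-L}\int_0^\infty \min\big(1,\theta^2\beta(y)^2\big)\frac{d\theta}{\theta^2} = 2^{1-L}\beta(y). \]
Since $\sum_y\beta(y) = 2$, the lemma follows on summing over $y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
For strings $\sigma_1,\dots,\sigma_N$, let
\[ J(\sigma_1,\dots,\sigma_N) := H\big(\tfrac{1}{2}(R_0+R_1)\big) - \tfrac{1}{2}H(R_0) - \tfrac{1}{2}H(R_1) \]
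be the mutual information between a uniformly random secret and the message. If all the strings are even, then Fano's inequality gives $J > 0.6$. If they are all odd, then $J \leq \TV(R_0,R_1)\ln 2 < 0.1$.

Start with independent uniformly random even strings, and replace them one at a time by uniformly random odd strings. When all the strings except $\sigma_i$ are held fixed, each of $R_0$, $R_1$ and $\frac{1}{2}(R_0+R_1)$ has the form $p_{\sigma_i}$ considered in Lemma \ref{entropy}. Each replacement therefore changes the expected value of $J$ by at most $2^{4-L}$. The total change is more than $\frac{1}{2}$, and so $N \geq 2^{L-5}$.
\end{proof}

\end{document}
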